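\documentclass[11pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,mathtools,esint,enumitem}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\mm}{\mathfrak m}
\newcommand{\sfd}{{\sf d}}
\newcommand{\sfr}{{\sf r}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Per}{{\rm Per}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\renewcommand{\d}{{\rm d}}
\renewcommand{\phi}{\varphi}
\newcommand{\step}[1]{\smallskip\noindent\textsc{#1}.}

\title[Optimal stability for the $p$-Sobolev inequality]{Optimal quantitative stability for the sharp $p$-Sobolev inequality on Riemannian manifolds with nonnegative Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
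\begin{abstract}
We prove a quantitative stability estimate for the sharp $p$-Sobolev inequality on complete $n$-dimensional manifolds with nonnegative Ricci curvature and Euclidean volume growth. For all $n\ge2$ and $1<p<n$, a function with deficit $\delta$ lies within $C\delta^{1/n}$ of a Euclidean bubble in relative gradient norm, where $C$ depends only on $n$ and $p$. The exponent $1/n$ is optimal for every asymptotic volume ratio in $(0,1)$. On a nonflat manifold with nonnegative sectional curvature, we also show that the bubble has scale at least $c\,\delta^{-1/n}$ and that its center can be prescribed up to isometries. The proof uses optimal transport towards infinity to construct solutions of $\Delta f=n$ whose Hessian is close to the metric.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
This paper concerns complete connected Riemannian manifolds $(M,g)$ of dimension $n\ge2$ such that
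\begin{equation}\label{eq:AVR}
{\sf Ric}_g\ge0,\qquad \theta\coloneqq{\sf AVR}(M)=\lim_{r\to\infty}\frac{{\rm Vol}_g(B_r(x))}{\omega_nr^n}>0.
\end{equation}
Let $p\in(1,n)$, $p'=p/(p-1)$ and $p^*=np/(n-p)$, and let $S_{n,p}$ be the Euclidean Sobolev constant of Aubin and Talenti \cite{Aub,Tal76}. Balogh and Krist\'aly \cite{BK} (see also \cite{Bre,Kri}) proved the sharp inequality
\begin{equation}\label{eq:sob}
\|u\|_{p^*}\le\theta^{-1/n}S_{n,p}\|\nabla u\|_p,\qquad u\in\dot W^{1,p}(M)\coloneqq\{u\in L^{p^*}:|\nabla u|\in L^p\}.
\end{equation}
With $\sfd_z$ the distance from $z\in M$, the \emph{Euclidean bubbles} are the functions
\[
U_{a,\lambda,z}\coloneqq a\big(1+(\sfd_z/\lambda)^{p'}\big)^{-\frac{n-p}p},\qquad a\in\R,\ \lambda>0,\ z\in M.
\]
For $u\ne0$ we define the deficit and the distance from the bubbles by
\[
\delta(u)\coloneqq1-\frac{\|u\|_{p^*}}{\theta^{-1/n}S_{n,p}\|\nabla u\|_p},\qquad
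{\rm dist}(u)\coloneqq\inf_{a,\lambda,z}\frac{\|\nabla(u-U_{a,\lambda,z})\|_p}{\|\nabla u\|_p}.
\]

In $\R^n$ one has ${\rm dist}(u)\le C\delta(u)^{1/\max\{2,p\}}$, and this exponent is optimal. This is due to Bianchi and Egnell \cite{BE} for $p=2$ and to Figalli and Zhang \cite{FZ} in general. When $\theta<1$, inequality \eqref{eq:sob} has no nonzero extremal functions \cite{NV2}, so there is no family of optimizers around which to linearize. Nobili and Violo nevertheless showed that ${\rm dist}(u)$ is small whenever $\delta(u)$ is, first for $p=2$ \cite{NV1} and then for all $p$ \cite[Theorem 1.1]{NV3}. Their proofs are by compactness and give no rate.

The closest quantitative results assume a positive lower Ricci bound. Dimension-dependent H\"older estimates hold for the L\'evy--Gromov inequality \cite{CMM} and for Obata's theorem \cite{CMS}. Fathi and Violo \cite{FV} obtained sharp rates for the \emph{distribution} of an almost extremal function of the $L^2$-Sobolev inequality. To our knowledge, no rate for ${\rm dist}(u)$ was known under \eqref{eq:AVR}.

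\medskip
\noindent\textbf{Main results}. We determine the optimal rate in the whole range of $n$ and $p$.

\begin{theorem}\label{thm:main}
For every $n\ge2$ and $p\in(1,n)$ there is $C=C(n,p)$ such that, for every $n$-dimensional manifold $(M,g)$ as in \eqref{eq:AVR} and every $0\ne u\in\dot W^{1,p}(M)$,
\[
{\rm dist}(u)\le C\,\delta(u)^{1/n}.
\]
\end{theorem}

\begin{theorem}\label{thm:sharp}
For every $n\ge2$, $p\in(1,n)$ and $\theta\in(0,1)$ there are a complete rotationally symmetric metric on $\R^n$ with ${\sf Sect}\ge0$ and ${\sf AVR}=\theta$, a constant $c>0$, and functions $u_j$ such that
\[
0<\delta(u_j)\to0,\qquad{\rm dist}(u_j)\ge c\,\delta(u_j)^{1/n}.
\]
\end{theorem}

Under a sectional curvature bound, the same rate governs the vanishing of almost extremal functions. The following is a quantitative form of \cite[Theorem 1.2]{NV3}.

\begin{theorem}\label{thm:sect}
Assume ${\sf Sect}_g\ge0$ and $\theta\in(0,1)$. Write $M=\R^k\times N$, where $N$ contains no line, and fix $y_0\in N$ and $p\in(1,n)$. There are $\delta_0,C>0$, depending on $M,y_0,p$, with the following property. If $0<\delta\le\delta_0$ and $\delta(u)\le\delta$, then there is a bubble $U=U_{a,\lambda,z}$ with $z\in\R^k\times\{y_0\}$ and
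\[
\|\nabla(u-U)\|_p\le C\delta^{1/n}\|\nabla u\|_p,\qquad\lambda\ge C^{-1}\delta^{-1/n},\qquad\sup|U|\le C\delta^{1/p^*}\|u\|_{p^*}.
\]
\end{theorem}

We add a few remarks on these statements.
\begin{enumerate}[label=\roman*)]
\item Theorem \ref{thm:main} shows that \cite[Theorem 1.1]{NV3} holds with $\delta=c(n,p)\eps^n$. No lower bound on $\theta$ enters the constant.
\item For $n\ge3$ we have $1/n<1/\max\{2,p\}$. Hence the Euclidean estimate fails under \eqref{eq:AVR}, even for $p=2$ and with a constant depending on $M$. The reason is that rounding off the tip of a cone at scale $\eps$ costs $\eps^n$ in the deficit, but shifts distance functions by $\eps$.
\item The proof also shows that balls around the center of the bubble have almost conical volume, with the same rate (Theorem \ref{thm:precise}).
\item We treat smooth manifolds only. The qualitative results of \cite{NV3} also hold on ${\sf RCD}(0,N)$ and Alexandrov spaces, and we make no claim there.
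\end{enumerate}

The core of the proof is a stability result for a torsion inequality (Section \ref{sec:torsion}). An almost optimal function is calibrated by a transport potential, which we replace by a solution of $\Delta f=n$. The squared $L^2$ norm of $\nabla^2f-g$ turns out to be bounded \emph{linearly} by the deficit. For $n\ge3$, integration along geodesics then bounds $\nabla f-\sfd_z\nabla\sfd_z$ in weak $L^n$, which controls the $L^p$ norm for $p<n$. For $n=2$ we use a Bonnesen inequality instead. Sections \ref{sec:radial} and \ref{sec:proof} apply this result to dyadic truncations of $u$ and match the resulting centers.

Several ingredients come from earlier work. Transport proofs of Sobolev inequalities are due to Cordero-Erausquin, Nazaret and Villani \cite{CNV}, and under \eqref{eq:AVR} to Krist\'aly \cite{Kri}. The use of transport for sharp stability goes back to \cite{FMP}. We also use Talenti's level set method \cite{Tal79} and Weinberger's $P$-function \cite{Wei}. Passing from integral Hessian bounds to distance functions is an idea of Cheeger and Colding \cite{CC}.

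\section{Preliminaries}
Constants $C,c>0$ depend only on $n$ and $p$ unless stated otherwise, and $a\simeq b$ means $cb\le a\le Cb$. In the presence of a small parameter ($\eps$ or $\delta$), $o(1)$ denotes a quantity bounded by a function of that parameter which tends to zero with it and depends only on $n,p$. We write $o(R)$ for $R\,o(1)$.

From now on, integrals, norms and perimeters on $M$ refer to the measure
\[
\mm\coloneqq(\theta\omega_n)^{-1}{\rm Vol}_g .
\]
The model space is $(0,\infty)$ with the measure $\mm_0\coloneqq nr^{n-1}\d r$.

\subsection{Comparison geometry}
The isoperimetric inequality of \cite{Bre,BK} and its functional form read
\begin{equation}\label{eq:iso}
\Per(E)\ge n\,\mm(E)^{1-1/n},\qquad n\|h\|_{n/(n-1)}\le\|\nabla h\|_1,
\end{equation}
for bounded $E$ and compactly supported $h$. By Bishop--Gromov and \eqref{eq:iso}, respectively,
\begin{equation}\label{eq:mono}
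\frac{\mm(B_r(x))}{r^n}\ \text{ decreases to }1,\qquad\mm(B_r(x))^{1/n}-r\ \text{ is nondecreasing in }r.
\end{equation}
Fix $z\in M$ and let $\gamma_x\colon[0,1]\to M$ be the minimizing geodesic from $z$ to $x$, which is unique for a.e.\ $x$. Jacobian comparison gives
\begin{equation}\label{eq:mcp}
\int h(\gamma_x(t))\,\d\mm(x)\le t^{-n}\int h\,\d\mm,\qquad h\ge0,\ t\in(0,1].
\end{equation}
We use the following standard consequences of ${\sf Ric}_g\ge0$. Their constants do not depend on $\theta$.
\begin{itemize}
\item Poincar\'e inequalities hold on balls \cite{Bus}. The maximal operator $\mathcal M$ is of weak type $(1,1)$, and Lipschitz functions satisfy \cite{HK}
\begin{equation}\label{eq:haj}
|h(x)-h(y)|\le C\sfd(x,y)\big(\mathcal M|\nabla h|(x)+\mathcal M|\nabla h|(y)\big).
\end{equation}
\item Nonnegative subharmonic functions satisfy $\sup_{B_r}h\le C\fint_{B_{2r}}h$ \cite{LS}. By Bochner's formula, this applies to $|\nabla f|^2$ whenever $\Delta f$ is constant.
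\item If $h$ is harmonic in $B_{2r}$, then $|\nabla h|\le Cr^{-1}\fint_{B_{2r}}|h|$ in $B_r$. If also $h>0$, then $|\nabla\log h|\le C/r$ in $B_r$ \cite{CY}.
\end{itemize}

We recall Talenti's proof \cite{Tal79} of the next estimate, to show that its constant is uniform.

\begin{lemma}\label{lem:L1}
Let $B$ be a ball with $\mm(B)\le C$, and let $\psi\in W^{1,2}_0(B)$ be such that $\Delta\psi$ is a measure in $B$ of total variation at most $\Lambda$. Then $\|\psi\|_1+\|\nabla\psi\|_q\le C_q\Lambda$ for $1\le q<n/(n-1)$.
\end{lemma}
\begin{proof}
Put $Z(t)=\mm(\{|\psi|>t\})$ and $e_q(t)=-\frac{\d}{\d t}\int_{\{|\psi|>t\}}|\nabla\psi|^q$. Testing with truncations of $\psi$ gives $e_2\le\Lambda$. Hence $e_q\le\Lambda^{q/2}(-Z')^{1-q/2}$ by H\"older's inequality. The coarea formula and \eqref{eq:iso} give $nZ^{1-1/n}\le e_1\le\Lambda^{1/2}(-Z')^{1/2}$. Therefore $e_q\le\Lambda^qZ^{-q(1-1/n)}(-Z')$, and we integrate in $t$. The bound on $\|\psi\|_1$ follows from \eqref{eq:iso}.
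\end{proof}

\subsection{Rearrangements and Young's inequality}
Let $u\ge0$ be Lipschitz with compact support. We denote by $u_*$ the nonincreasing function on $(0,\infty)$ with $\mm_0(\{u_*>t\})=\mm(\{u>t\})$ for all $t>0$. By \eqref{eq:iso}, $u_*$ is Lipschitz and the P\'olya--Szeg\H{o} inequality holds (see \cite{BK,NV2}). Applying it to the truncations of $u$ between two levels, we obtain, for $q\ge1$ and bounded Borel $k\ge0$,
\begin{equation}\label{eq:PS}
0\le\int k(u)|\nabla u|^q\,\d\mm-\int k(u_*)|u_*'|^q\,\d\mm_0\le\sup k\cdot\Big(\int|\nabla u|^q\,\d\mm-\int|u_*'|^q\,\d\mm_0\Big).
\end{equation}

For vectors $a,b$ set
\[
\beta(a,b)\coloneqq\frac{|a|^p}p+\frac{|b|^{p'}}{p'}-\langle a,b\rangle\ge0,\qquad J(b)\coloneqq|b|^{p'-2}b,\qquad F_q(a)\coloneqq|a|^{q/2-1}a.
\]
Since $\beta(a,b)$ is the first order Taylor remainder of $|\cdot|^p/p$ at $J(b)$, we have the elementary equivalences (see, e.g., \cite{DE})
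\begin{equation}\label{eq:beta}
\beta(a,b)\simeq|F_p(a)-F_{p'}(b)|^2,\qquad|F_q(a)-F_q(b)|\simeq|a-b|(|a|+|b|)^{q/2-1}\quad(q=p,p').
\end{equation}
In particular,
\begin{equation}\label{eq:tri}
\beta(a,b)\le C\beta(a,\tilde b)+C|F_{p'}(b)-F_{p'}(\tilde b)|^2,\qquad|a|^p\le C\beta(a,b)+C|b|^{p'}.
\end{equation}
For vector fields, \eqref{eq:beta} and, when $p<2$, H\"older's inequality give
\begin{equation}\label{eq:betaLp}
\int\beta(a,b)\le\eps\le C,\quad\|b\|_{p'}\le C\qquad\Longrightarrow\qquad\|a-J(b)\|_p\le C\eps^{1/\max\{2,p\}}.
\end{equation}

\subsection{Transport towards infinity}
The next lemma is a limiting form of the construction in \cite{Kri}.

\begin{lemma}\label{lem:pot}
Let $E\subset M$ be bounded and open, with $\mm(E)=L^n>0$. There is an $L$-Lipschitz function $\phi\colon M\to\R$ such that $\Delta\phi\ge n\mathbf 1_E$ in the sense of distributions, and $|\nabla\phi|$ pushes $\mm|_E$ forward to $\mm_0|_{(0,L)}$.
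\end{lemma}
\begin{proof}
By scaling, let $L=1$. Fix $\bar x\in M$ and put $B_R=B_R(\bar x)$. By \cite{McC}, the optimal map from $\mm|_E$ to $\mm|_{B_R}/\mm(B_R)$ is $T_R=\exp(R\nabla\phi_R)$, where $\phi_R$ is a supremum of functions of the form $-\sfd_y^2/(2R)+{\rm const}$ with $y\in\overline B_R$. We normalize $\phi_R(\bar x)=0$. On each compact set, these functions have slope at most $1+O(1/R)$ and are semiconvex uniformly in $R\ge1$, by Hessian comparison on a neighborhood of that set. Laplacian comparison gives $\Delta\phi_R\ge-n/R$ on $M$.

The Jacobian equation \cite[Theorem 4.2]{CEMS} and the determinant--trace inequality \cite[Proposition 2.1]{Kri} give, a.e.\ in $E$,
\[
R\le\mm(B_R)^{1/n}=(\det DT_R)^{1/n}\le1+\frac Rn\Delta_{ac}\phi_R.
\]
The singular part of $\Delta\phi_R$ is nonnegative, so $\Delta\phi_R\ge n\mathbf 1_E-n/R$. Along a sequence $R\to\infty$, the functions $\phi_R$ converge locally uniformly to a $1$-Lipschitz function $\phi$. By uniform semiconvexity, $\nabla\phi_R\to\nabla\phi$ a.e. Finally, $|\nabla\phi_R|=\sfd_{\bar x}(T_R)/R+O(1/R)$ a.e.\ in $E$, and $\mm(B_{rR})/\mm(B_R)\to r^n$. This identifies the law of $|\nabla\phi|$.
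\end{proof}

\section{Stability of a torsion inequality}\label{sec:torsion}
Throughout this section, $w\ge0$ is Lipschitz with compact support and $\mm(\{w>0\})\le10^n$. We set
\[
\cD(w)\coloneqq\int\Big(\frac{|\nabla w|^p}p-nw\Big)\d\mm+\frac1{p'}\int_0^{10}r^{p'}\d\mm_0,\qquad W(r)\coloneqq\frac{(10^{p'}-r^{p'})_+}{p'}.
\]
An integration by parts shows that $\cD(w)$ is a sum of two nonnegative terms:
\begin{equation}\label{eq:Dsplit}
\cD(w)=\frac1p\Big(\int|\nabla w|^p\,\d\mm-\int|w_*'|^p\,\d\mm_0\Big)+\int_0^{10}\beta(-w_*',r)\,\d\mm_0.
\end{equation}
We assume that $\cD(w)\le\eps$, with $\eps>0$ sufficiently small depending on $n,p$.

\subsection{The Hessian estimate}
\begin{proposition}\label{prop:hess}
There are a point $x_0\in M$, a Borel set $\cN$, and a smooth solution of $\Delta f=n$ in $B_8$, where $B_r\coloneqq B_r(x_0)$, with the following properties.
\begin{enumerate}[label={\rm\roman*)}]
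\item We have $\mm(B_{10})\le C$, $\mm(\cN)\le\eps$, and $w=W(\sfd_{x_0})+o(1)$ on $M\setminus\cN$. Moreover, $\int_Q|\nabla w|^p\le C(\mm(Q)+\eps)$ for every Borel set $Q$.
\item In $B_6$ we have $|\nabla f|\le C$ and $f=\sfd_{x_0}^2/2+o(1)$. Moreover, $\int_{B_6}\beta(-\nabla w,\nabla f)\le C\eps$.
\item For $s\le16$ let $\Omega_s\coloneqq B_6\cap\{f<s\}$ and $\sigma(s)\coloneqq\mm(\Omega_s)^{1/n}$, and let $\sfr\coloneqq\sigma\circ f$. Then $\sfr$ pushes $\mm|_{\Omega_s}$ forward to $\mm_0|_{(0,\sigma(s))}$, and $\sfr=\sfd_{x_0}+o(1)$ in $B_5$. Moreover,
\[
\int_{\Omega_s}|\nabla f|^2\le\int_{\Omega_s}\sfr^2,\qquad\int_{B_5}(|\nabla f|-\sfr)^2+\int_7^8\big(\Per(\Omega_s)-n\sigma(s)^{n-1}\big)\d s\le C\eps.
\]
\item We have $\int_{B_5}|\nabla^2f-g|^2\le C\eps$.
\end{enumerate}
\end{proposition}
\begin{proof}
\step{Step 1: duality} Choose a bounded open set $E\supset\{w>0\}$ with $\mm(E)=10^n$. Let $\phi$ be given by Lemma \ref{lem:pot}, and let $\mu\coloneqq\Delta\phi-n\mathbf 1_E\ge0$. Integrating by parts and using the law of $|\nabla\phi|$, we get
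\begin{equation}\label{eq:dual}
\int_E\beta(-\nabla w,\nabla\phi)+\int w\,\d\mu=\cD(w)\le\eps.
\end{equation}
Since $|\nabla\phi|\le10$, this and \eqref{eq:tri} prove the last claim of i).

\step{Step 2: rough shape of $w$ and $\phi$} Fix a small $\tau>0$, on which $o(1)$ may depend for the moment. Let
\[
\rho\coloneqq W^{-1}(\min\{w,W(\tau)\})\in[\tau,10],\qquad A\coloneqq\{\tau<\rho<10\}.
\]
By \eqref{eq:Dsplit} and \eqref{eq:betaLp}, $\|w_*'-W'\|_{L^p(\mm_0)}=o(1)$. Hence $w_*=W+o(1)$ locally uniformly in $(0,\infty)$. It follows that $\mm(\{\rho=\tau\})=\tau^n+o(1)$, and that $\mm(\{\rho<r\})=r^n+o(1)$ for $\tau<r\le10$. From \eqref{eq:PS} with $q=p$ and with $q=1$ we get
\[
\int|\nabla\rho|^p\le\mm(A)+o(1),\qquad\int|\nabla\rho|\ge\mm(A)-o(1).
\]
Thus $\int_A(|\nabla\rho|^p-p|\nabla\rho|+p-1)=o(1)$, and by strict convexity
\begin{equation}\label{eq:eik}
\int_A\big||\nabla\rho|-1\big|=o(1).
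\end{equation}

Let $G=(|\nabla\rho|-1)_+$. The set $\{\mathcal MG>1\}$ has measure $o(1)$, so we can choose $x_0$ outside it with $\rho(x_0)=\tau$. By \eqref{eq:haj}, $\rho\le C\tau$ on $B_{10\tau}\setminus\{\mathcal MG>1\}$. For a.e.\ $x\in B_{10}$, the geodesic $\gamma_x$ from $x_0$ satisfies
\[
\rho(x)\le\rho(\gamma_x(\tau))+\sfd_{x_0}(x)+10\int_\tau^1G(\gamma_x(t))\,\d t.
\]
By \eqref{eq:mcp}, we deduce that $\rho<\sfd_{x_0}+C\tau$ on $B_{10}$, outside a set of measure $o(1)$.

So for $r\le10-C\tau$ the ball $B_r$ lies, up to measure $o(1)$, in the set $\{\rho<r+C\tau\}$, which has measure $(r+C\tau)^n+o(1)$. On the other hand, $\mm(B_r)\ge r^n$. Using also \eqref{eq:mono}, we obtain $\mm(B_r\triangle\{\rho<r\})\le C\tau+o(1)$ for all $r\le10$. We now let $\tau\to0$ sufficiently slowly as $\eps\to0$. Then \eqref{eq:eik} still holds, and
\begin{equation}\label{eq:rough}
\mm(B_r)=r^n+o(1)\ \ (r\le10),\qquad\mm(B_{10}\setminus A)=o(1),\qquad\int\big|\rho-\min\{\sfd_{x_0},10\}\big|=o(1).
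\end{equation}

On $A$ we have $-\nabla w=\rho^{p'-1}\nabla\rho$. By \eqref{eq:dual}, \eqref{eq:betaLp} and \eqref{eq:eik}, $\|\nabla\phi-\rho\nabla\rho\|_{L^1(A)}=o(1)$. By \eqref{eq:rough} and the Poincar\'e inequality, after adding a constant to $\phi$ we have $\|\phi-\sfd_{x_0}^2/2\|_{L^1(B_{10})}=o(1)$. Both functions are $10$-Lipschitz there, so by \eqref{eq:mono}
\begin{equation}\label{eq:phirough}
\phi=\sfd_{x_0}^2/2+o(1)\qquad\text{in }B_9.
\end{equation}

\step{Step 3: the exceptional set} We use a De Giorgi iteration. Let $h=|w-W(\sfd_{x_0})|$ and $Z(s)=\mm(\{h>s\})$. By \eqref{eq:rough} there is a positive $s_0=o(1)$ with $Z(s_0)=o(1)$. For $0<s<s'$, apply \eqref{eq:iso} to $\min\{(h-s)_+,s'-s\}$ and use Step 1. This gives
\[
(s'-s)Z(s')^{1-1/n}\le\int_{\{h>s\}}|\nabla h|\le C(Z(s)+\eps).
\]
If $Z(s)>\eps$, it follows that $Z(s+C_1Z(s)^{1/n})\le Z(s)/2$ for a suitable constant $C_1$. Iterating from $s_0$, we reach a level $s\le s_0+CZ(s_0)^{1/n}=o(1)$ with $Z(s)\le\eps$. The set $\cN\coloneqq\{h>s\}$ satisfies i).

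\step{Step 4: construction of $f$} Let $s_1=W(9)/2$. By i), $B_9\cap\{w\le s_1\}\subset\cN$. In particular, $\mm(B_9\setminus E)\le\eps$. Take a cutoff $\chi$ supported in $B_9$, with $\chi=1$ on $B_8$ and $|\nabla\chi|\le2$, and put $\zeta=\chi\,(s_1-w)_+$. By i), $\int|\nabla\zeta|\le C\eps$. Hence
\[
s_1\mu(B_8)\le\int w\,\d\mu+\int\zeta\,\d\mu\le\eps-\int\langle\nabla\zeta,\nabla\phi\rangle\le C\eps.
\]
Thus $\Delta\phi-n$ has total variation at most $C\eps$ in $B_8$.

Let $f$ solve $\Delta f=n$ in $B_8$ with $f-\phi\in W^{1,2}_0(B_8)$. Lemma \ref{lem:L1} gives
\begin{equation}\label{eq:fphi}
\int_{B_8}|f-\phi|+|\nabla f-\nabla\phi|\le C\eps.
\end{equation}
Testing the equation with $f-\phi$ gives $\|\nabla f\|_{L^2(B_8)}\le C$. So $|\nabla f|\le C$ in $B_7$, by the mean value inequality. Together with \eqref{eq:phirough} and \eqref{eq:fphi}, this shows that $f=\sfd_{x_0}^2/2+o(1)$ in $B_6$. For bounded vectors we have $|F_{p'}(a)-F_{p'}(b)|^2\le C|a-b|$. Therefore the last claim of ii) follows from \eqref{eq:tri}, \eqref{eq:dual}, \eqref{eq:fphi} and $\mm(B_6\setminus E)\le\eps$.

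\step{Step 5: level sets of $f$} By ii) and \eqref{eq:rough}, we have $B_5\subset\Omega_{13}$, $\Omega_{16}\Subset B_6$ and $\sigma(s)=\sqrt{2s_+}+o(1)$. The critical set of $f$ is negligible because $\Delta f\ne0$. Hence $\sigma^n$ is absolutely continuous, and the first two claims of iii) follow. For a.e.\ $s$, with respect to the normalized surface measure,
\[
\int_{\partial\Omega_s}|\nabla f|=n\sigma^n,\qquad\int_{\partial\Omega_s}|\nabla f|^{-1}=(\sigma^n)'.
\]
Set $\xi\coloneqq n\sigma^n(\sigma\sigma'-1)$, with $\xi=0$ where $\sigma=0$. For bounded Borel $k$ vanishing on $(16,\infty)$, the coarea formula gives
\begin{align}
\int k\,\xi\,\d s&=\int_{B_6}k(f)(\sfr^2-|\nabla f|^2)\label{eq:co1}\\
&=\int_{B_6}k(f)(|\nabla f|-\sfr)^2+2\int k\,\sigma\big(\Per(\Omega_s)-n\sigma^{n-1}\big)\d s.\label{eq:co2}
\end{align}
In particular, $\xi\ge0$ by \eqref{eq:iso}.

The law of $|\nabla\phi|$ gives an estimate in the opposite direction. Every Borel set $Q\subset E$ satisfies $\int_Q|\nabla\phi|^2\ge\frac n{n+2}\mm(Q)^{1+2/n}$. Take $Q=\Omega_{16}\cap E$ and use \eqref{eq:fphi} to get
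\[
\int_{\Omega_{16}}|\nabla f|^2\ge\int_Q|\nabla\phi|^2-C\eps\ge\frac n{n+2}\sigma(16)^{n+2}-C\eps=\int_{\Omega_{16}}\sfr^2-C\eps.
\]
By \eqref{eq:co1}, this says that
\begin{equation}\label{eq:xi}
\int_{-\infty}^{16}\xi\,\d s\le C\eps.
\end{equation}
Now \eqref{eq:co1} and \eqref{eq:co2} prove iii). They also give $\int_{\Omega_{16}}(|\nabla f|-\sfr)^2\le C\eps$.

\step{Step 6: Bochner's formula} We have $(\sigma^2/2-s)'=\xi/(n\sigma^n)$. So by \eqref{eq:xi} there is a constant $c_0=o(1)$ such that $\sigma(s)^2/2=s+c_0+O(\eps)$ for $s\in[13,15]$. The function $P\coloneqq|\nabla f|^2/2-f-c_0$ satisfies
\[
\Delta P\ge|\nabla^2f|^2-n=|\nabla^2f-g|^2,\qquad P=\tfrac12(|\nabla f|^2-\sfr^2)+O(\eps)\ \text{ on }\{13\le f\le15\}.
\]
Fix a smooth $\chi\ge0$ with $\chi=1$ on $(-\infty,13]$ and $\chi=0$ on $[15,\infty)$. Put $k(s)=n\chi'(s)+2(s+c_0)\chi''(s)$. Then $\Delta(\chi(f))=k(f)+2\chi''(f)P$, and therefore
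\[
\int_{B_5}|\nabla^2f-g|^2\le\int_{B_6}P\,\Delta(\chi(f))=\int_{B_6}k(f)P+2\int_{B_6}\chi''(f)P^2.
\]
The first integral on the right is $O(\eps)$ by \eqref{eq:co1} and \eqref{eq:xi}. The second is $O(\eps)$ because $P^2\le C(|\nabla f|-\sfr)^2+C\eps^2$ on the support of $\chi''(f)$. This proves iv).
\end{proof}

\subsection{Comparison with distance functions}
We keep the notation of Proposition \ref{prop:hess} and set $\ell\coloneqq\eps^{1/n}$.

\begin{proposition}\label{prop:dist}
There is a point $z_0$ with $\sfd(z_0,x_0)=o(1)$ and the following property. Let $K\ge0$, let $\eps$ be small depending also on $K$, and let $\sfd(z,z_0)\le K\ell$. Then
\begin{align}
\|\nabla f-\sfd_z\nabla\sfd_z\|_{L^p(B_1(z))}&\le C_K\ell,\label{eq:d1}\\
\mm(B_1(z))&\le1+C_K\ell,\label{eq:d2}\\
\|\nabla w+\sfd_z^{p'-1}\nabla\sfd_z\|_{L^p(B_1(z))}&\le C_K\ell.\label{eq:d3}
\end{align}
If $n\ge3$, then moreover
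\begin{equation}\label{eq:d4}
|\nabla f|\le C\sfd_{z_0}\ \text{ in }B_2(z_0),\qquad\fint_{B_r(z)}|\nabla f-\sfd_z\nabla\sfd_z|^p\le C_K\ell^p\quad\text{for all }r\le1.
\end{equation}
\end{proposition}
\begin{proof}
\step{Step 1: proof of \eqref{eq:d4} and \eqref{eq:d1} for $n\ge3$} Let $z_0$ be a minimum point of $f$ in $\overline B_5$. Then $\sfd(z_0,x_0)=o(1)$. For $r\le4$, the function $f(x)-f(z_0)+\frac n2(r^2-t^2)$ is positive and harmonic in the ball of radius $r$ around $(z_0,0)$ in $M\times\R$. Its value at the center is $nr^2/2$. The Cheng--Yau estimate gives $|\nabla f|\le Cr$ in $B_{r/2}(z_0)$, which is the first part of \eqref{eq:d4}.

Let $Y\coloneqq\nabla f-\sfd_z\nabla\sfd_z$ and $H\coloneqq|\nabla^2f-g|\,\mathbf 1_{B_5}$. For $\ell\le s\le1$ we have $|Y|\le C_Ks$ in $B_s(z)$. Let $\ell\le s<r\le1$. Along the geodesic $\gamma_x$ from $z$ to $x\in B_r(z)$, we have $Y=\nabla f-t\dot\gamma_x$. Its covariant derivative is $(\nabla^2f-g)\dot\gamma_x$, so
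\[
|Y(x)|\le C_Ks+I_s(x),\qquad I_s(x)\coloneqq r\int_{s/r}^1H(\gamma_x(t))\,\d t.
\]
By Minkowski's inequality, \eqref{eq:mcp}, Proposition \ref{prop:hess} iv) and $n>2$,
\[
\|I_s\|_{L^2(B_r(z))}\le Cr\ell^{n/2}\int_{s/r}^1t^{-n/2}\,\d t\le Cs\,(r\ell/s)^{n/2}.
\]
Chebyshev's inequality yields the weak $L^n$ bound
\[
\mm\big(B_r(z)\cap\{|Y|>(C_K+1)s\}\big)\le Cr^n(\ell/s)^n,\qquad s\ge\ell.
\]
For $s\ge r$ the set on the left is empty. Since $p<n$ and $r^n\le\mm(B_r(z))$, integration in $s$ gives the second part of \eqref{eq:d4}. Taking $r=1$ gives \eqref{eq:d1}.

\step{Step 2: proof of \eqref{eq:d1} for $n=2$} Here $p<2$. The surface $M$ is diffeomorphic to the plane and has total curvature $2\pi(1-\theta)$; see \cite{SST}. We use the Bonnesen inequality of Burago and Zalgaller (see \cite{BZ,Oss}): a smooth topological disc with area $A$, boundary length $L$, inradius $r_{in}$ and total positive curvature $\omega^+$ satisfies $A\le r_{in}L-(\pi-\omega^+/2)r_{in}^2$. For a disc $D\subset M$, this gives
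\begin{equation}\label{eq:bon}
\big(\tfrac12\Per(D)-r_{in}\big)^2\le\tfrac14\Per(D)^2-\mm(D).
\end{equation}

By Proposition \ref{prop:hess} iii), there is a regular value $s\in[7,8]$ of $f$ with $\Per(\Omega_s)\le2\sigma+C\eps$, where $\sigma=\sigma(s)=\sqrt{2s}+o(1)$. One component $\Omega'$ of $\Omega_s$ contains the ball $B_{\sigma-o(1)}$, so $a\coloneqq\mm(\Omega_s\setminus\Omega')=o(1)$. By \eqref{eq:iso}, $2\sqrt{\sigma^2-a}+2\sqrt a\le2\sigma+C\eps$, whence $a\le C\eps^2$.

Let $D$ be the disc obtained by filling the holes of $\Omega'$. Then $\Per(D)\le2\sigma+C\eps$ and $\mm(D)\ge\sigma^2-C\eps$. By \eqref{eq:iso} again, $\mm(D\setminus\Omega')\le C\eps$. So, by \eqref{eq:mono}, every point of $D$ is within $C\ell$ of $\Omega'$. Thus $D\Subset B_5$, and $f\le s$ in $D$ by the maximum principle. By \eqref{eq:bon}, $D$ contains a ball $B_{\sigma-C\ell}(z_0)$.

Put $r=\sigma-(C+K)\ell\ge3$, so that $B_r(z)\subset D$. The function
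\[
h\coloneqq s-f-\tfrac12(r^2-\sfd_z^2)
\]
is superharmonic in $B_r(z)$ by Laplacian comparison, and it is nonnegative on the boundary. Hence $h\ge0$ in $B_r(z)$. For $K=0$ this gives $f(z_0)\le o(1)$, so $\sfd(z_0,x_0)=o(1)$. Furthermore,
\[
\int_{B_r(z)}(s-f)\le\int_{\Omega_s}(s-f)=\frac12\int_{\Omega_s}|\nabla f|^2\le\frac12\int_{\Omega_s}\sfr^2=\frac{\sigma^4}4,
\]
while $\int_{B_r(z)}\frac12(r^2-\sfd_z^2)=\int_0^rt\,\mm(B_t(z))\,\d t\ge r^4/4$. Therefore $\int_{B_r(z)}h\le C_K\ell$.

By \cite[Theorem 6.33]{CC}, there is a cutoff supported in $B_3(z)$, equal to $1$ on $B_2(z)$, whose Laplacian is bounded by $C$. Testing with it gives $(-\Delta h)(B_2(z))\le C_K\ell$. Write $h=\psi+h_1$ in $B_2(z)$, with $\psi\in W^{1,2}_0(B_2(z))$ and $h_1$ harmonic. Since $p<2$, Lemma \ref{lem:L1} gives $\|\psi\|_1+\|\nabla\psi\|_p\le C_K\ell$. Then $\|h_1\|_1\le C_K\ell$, so $|\nabla h_1|\le C_K\ell$ in $B_1(z)$. As $\nabla h=\sfd_z\nabla\sfd_z-\nabla f$, this proves \eqref{eq:d1}.

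\step{Step 3: proof of \eqref{eq:d2} and \eqref{eq:d3}} By \eqref{eq:d1} and Proposition \ref{prop:hess} iii), $\|\sfr-\sfd_z\|_{L^1(B_1(z))}\le C_K\ell$. Using \eqref{eq:mono} and the law of $\sfr$, we get
\[
\frac{\mm(B_1(z))}{n+1}\le\int_0^1\mm(B_r(z))\,\d r=\int_{B_1(z)}(1-\sfd_z)\le\int_{B_5}(1-\sfr)_++C_K\ell\le\frac1{n+1}+C_K\ell.
\]
This is \eqref{eq:d2}. By \eqref{eq:mono}, it implies $\mm(B_r(z))\le C_Kr^n$ for $\ell\le r\le1$.

Since $\max\{2,p\}\le n$, Proposition \ref{prop:hess} ii) and \eqref{eq:betaLp} give $\|\nabla w+J(\nabla f)\|_{L^p(B_6)}\le C\ell$. It remains to bound $J(\nabla f)-J(\sfd_z\nabla\sfd_z)$. If $p\le2$, the map $J$ is Lipschitz on bounded sets, and \eqref{eq:d1} suffices. If $p>2$, then $n\ge3$ and $|J(a)-J(b)|^p\le C|a-b|^p|b|^{p'-p}$. We apply \eqref{eq:d4} on dyadic annuli outside $B_\ell(z)$, and use $|\nabla f|\le C_K\ell$ inside. This gives
\[
\int_{B_1(z)}|J(\nabla f)-J(\sfd_z\nabla\sfd_z)|^p\le C_K\ell^{n+p'}+C_K\ell^p\sum_{j\ge0}2^{-j(n+p'-p)}\le C_K\ell^p.\qedhere
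\]
\end{proof}

\section{The radial problem}\label{sec:radial}
We now show that suitable truncations of an almost extremal function have small $\cD$. Let $u\ge0$ be Lipschitz with compact support, and let $\delta(u)\le\delta$, with $\delta>0$ small. Put $U(r)=(1+r^{p'})^{-(n-p)/p}$. Multiplying $u$ and $g$ by constants, we arrange that
\begin{equation}\label{eq:norm}
\int_0^\infty u_*^{p^*}\d\mm_0=\int_0^\infty U^{p^*}\d\mm_0,\qquad\int_0^1u_*^{p^*}\d\mm_0=\int_0^1U^{p^*}\d\mm_0.
\end{equation}
Since $U$ is a Euclidean extremal, we then have
\begin{equation}\label{eq:chain}
\int|U'|^p\d\mm_0\le\int|u_*'|^p\d\mm_0\le\int|\nabla u|^p\d\mm\le\int|U'|^p\d\mm_0+C\delta.
\end{equation}
Set $v\coloneqq u^{-p/(n-p)}$ and $v_*\coloneqq u_*^{-p/(n-p)}$, with values in $(0,\infty]$. Thus $\nabla u=-\frac{n-p}pv^{-n/p}\nabla v$ where $u>0$. Let
\[
\kappa\coloneqq np'-n-p'=\frac{n-p}{p-1}>0,\qquad\delta_R\coloneqq\delta R^\kappa,
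\]
and let $\bar R$ be the largest power of $2$ with $\bar R^{-\kappa}\ge\delta^{p/n}$. Note that $\delta_R\le\delta^{1-p/n}=o(1)$ for all $R\le\bar R$.

\begin{proposition}\label{prop:radial}
In this setting the following hold.
\begin{enumerate}[label={\rm\roman*)}]
\item $v_*(r)=(1+o(1))(1+r^{p'})$ for $1/2\le r\le10\bar R$.
\item The integral of $|\nabla u|^p$ over $\{v<1/2\}\cup\{v\ge v_*(\bar R/2)\}$ is at most $C\delta^{p/n}$.
\item For $1\le R\le\bar R$, let $w_R\coloneqq(v_*(10R)-v)_+/p'$. On $(M,R^{-2}g)$, the function $R^{-p'}w_R$ satisfies the assumptions of Section \ref{sec:torsion} with $\eps=C\delta_R$.
\end{enumerate}
\end{proposition}
\begin{proof}
\step{Step 1: the transport identity} We keep the remainder terms in the argument of \cite{CNV}. Let $T$ be the increasing map from $\{u_*>0\}$ onto $(0,\infty)$ that pushes $v_*^{-n}\mm_0$ forward to $(1+t^{p'})^{-n}\mm_0$. Let $S=T^{-1}$ and $q(t)=S(t)/(tS'(t))$. Then $S(1)=1$, the function $q$ is positive and locally Lipschitz, and
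\begin{equation}\label{eq:jac}
v_*(S(t))=(1+t^{p'})\,q(t)^{-1/n}\,\frac{S(t)}t.
\end{equation}
At $r=S(t)$ we have $T'+(n-1)T/r=(q+n-1)\,t/S$. Integrating by parts and changing variables, we get
\begin{equation}\label{eq:ibp}
(n-1)\int v_*^{-n}v_*'T\,\d\mm_0=n\int(1+t^{p'})^{1-n}\big(1+\Psi(q)\big)\d\mm_0,\qquad\Psi(q)\coloneqq\frac{q+n-1}{nq^{1/n}}-1.
\end{equation}
The left side is finite by H\"older's inequality. The boundary term vanishes because $Tr^{n-1}$ is increasing, so that $v_*^{1-n}Tr^{n-1}$ is bounded by a tail of that integral. Note that $\Psi(q)\ge c\min\{1,(q-1)^2\}$.

Let $I=\int(1+t^{p'})^{-n}t^{p'}\d\mm_0=\int v_*^{-n}T^{p'}\d\mm_0$. For $u_*=U$, identity \eqref{eq:ibp} reads $(n-1)p'I=n\int(1+t^{p'})^{1-n}\d\mm_0$. Expanding $\beta$, we therefore find
\[
\int v_*^{-n}\beta\Big(\frac{v_*'}{p'},T\Big)\d\mm_0+\frac n{(n-1)p'}\int(1+t^{p'})^{1-n}\Psi(q)\,\d\mm_0=\frac1p\Big(\int v_*^{-n}\Big|\frac{v_*'}{p'}\Big|^p\d\mm_0-I\Big).
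\]
By \eqref{eq:chain}, the right side is at most $C\delta$. With $\nu(t)\coloneqq\min\{t^n,t^{-\kappa}\}$, we conclude that
\begin{equation}\label{eq:rem}
\int v_*^{-n}\beta(v_*'/p',T)\,\d\mm_0+\int_0^\infty\min\{1,(q-1)^2\}\,\nu(t)\frac{\d t}t\le C\delta.
\end{equation}

\step{Step 2: pointwise bounds} The left side of \eqref{eq:jac} is nondecreasing. Taking logarithmic derivatives gives $tq'\le n+np'q$; that is, $(q+1/p')\,t^{-np'}$ is nonincreasing. Consequently, if $|q(t)-1|\ge\tau$ for some $\tau\in(0,1/2]$, then $|q-1|\ge\tau/2$ on an interval of length $c\tau t$ with endpoint $t$. By \eqref{eq:rem}, this forces $\tau^3\nu(t)\le C\delta$.

Let $\mathcal I=\{\nu\ge C_1\delta\}$, where $C_1$ is a large constant. This is an interval containing $1$, with left endpoint $t_0=(C_1\delta)^{1/n}$. On $\mathcal I$ we have
\begin{equation}\label{eq:pointwise}
|q(t)-1|\le C\Big(\frac\delta{\nu(t)}\Big)^{1/3}\le\frac1{10},\qquad\Big|\log\frac{S(t)}t\Big|\le C\Big(\frac\delta{\nu(t)}\Big)^{1/2}\le\frac1{10}.
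\end{equation}
The second estimate follows from $\log(S(t)/t)=\int_1^t(1/q-1)\,\d s/s$, the Cauchy--Schwarz inequality and \eqref{eq:rem}. Since $\delta/\nu=o(1)$ on $[1/4,20\bar R]$, claim i) follows from \eqref{eq:jac} and \eqref{eq:pointwise}.

\step{Step 3: conclusion} By \eqref{eq:jac} and \eqref{eq:pointwise}, $v_*(S(t_0))\ge1/2$. Hence $T\le t_0$ on $\{v_*<1/2\}$. Also, $T\ge\bar R/4$ for $r\ge\bar R/2$. By \eqref{eq:tri}, $|u_*'|^p\le Cv_*^{-n}(\beta(v_*'/p',T)+T^{p'})$. So the integral of $|u_*'|^p$ over these two regions is at most $C(\delta+t_0^{n+p'}+\bar R^{-\kappa})\le C\delta^{p/n}$. By \eqref{eq:PS} and \eqref{eq:chain}, this proves ii).

For iii), note that $v_*\le CR^{p'}$ on $(0,10R]$. By \eqref{eq:pointwise}, $|T^{p'/2}-r^{p'/2}|^2\le C\delta r^{p'}/\nu(r)$ for $S(t_0)\le r\le10R$. The interval $(0,S(t_0))$ has $\mm_0$-measure at most $C\delta$, and $T,r\le1$ on it. Therefore, by \eqref{eq:tri} and \eqref{eq:rem},
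\[
\int_0^{10R}\beta(v_*'/p',r)\,\d\mm_0\le C\delta R^{np'}+C\delta\int_0^{10R}\frac{r^{p'}}{\nu(r)}\,\d\mm_0\le C\delta R^{np'}.
\]
The function $w_R$ is a nondecreasing Lipschitz function of $u$, whose Lipschitz constant has $p$-th power at most $CR^{np'}$. So \eqref{eq:PS} and \eqref{eq:chain} give
\[
\int|\nabla w_R|^p\,\d\mm-\int|(w_R)_*'|^p\,\d\mm_0\le C\delta R^{np'}.
\]
Finally, $\mm(\{w_R>0\})\le(10R)^n$, and the rescaling multiplies both of the last two displayed quantities by $R^{-n-p'}$. Claim iii) follows from \eqref{eq:Dsplit}.
\end{proof}

\section{Quantitative stability}\label{sec:proof}
\subsection{Nonnegative Ricci curvature}
We prove a more precise form of Theorem \ref{thm:main}.

\begin{theorem}\label{thm:precise}
Let $(M,g)$ satisfy \eqref{eq:AVR}, and let $\delta(u)\le\delta$ with $0<\delta\le\delta_0(n,p)$. Then there are $z_1\in M$ and $\lambda>0$ such that
\begin{equation}\label{eq:vol}
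r\le\mm(B_r(z_1))^{1/n}\le r+C\delta^{1/n}\max\{r,\lambda\}\qquad\text{for all }r>0.
\end{equation}
Moreover, if $K\ge0$, $\delta\le\delta_0(n,p,K)$ and $\sfd(z,z_1)\le K\lambda\delta^{1/n}$, then there are $a\in\R$ and $\lambda'\in[\lambda/2,2\lambda]$ with
\[
\|\nabla(u-U_{a,\lambda',z})\|_p\le C_K\,\delta^{1/n}\|\nabla u\|_p.
\]
\end{theorem}
Theorem \ref{thm:main} follows by taking $K=0$. When $\delta(u)$ is not small, it follows by taking $a=0$.

\begin{proof}
\step{Step 1: reductions} By density, we may assume that $u$ is Lipschitz with compact support, after replacing $\delta$ by $2\delta$. Up to changing the sign of $u$, we have $b\coloneqq\|\nabla u_-\|_p^p/\|\nabla u\|_p^p\le1/2$. Applying \eqref{eq:sob} to $u_+$ and $u_-$ gives
\[
(1-\delta)^{p^*}\le(1-b)^{p^*/p}+b^{p^*/p}\le1-cb.
\]
Hence $b\le C\delta$ and $\delta(u_+)\le C\delta$. Since $\delta^{1/p}\le\delta^{1/n}$, we may replace $u$ by $u_+$. We then normalize as in \eqref{eq:norm}, so that $\|\nabla u\|_p\simeq1$, and we prove the theorem with $\lambda=1$.

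From now on, $R$ ranges over $1,2,4,\dots,\bar R$, and $\ell_R\coloneqq R\delta_R^{1/n}$. Apply Propositions \ref{prop:hess} and \ref{prop:dist} to the function in Proposition \ref{prop:radial} iii), and scale back to $g$. We obtain points $x_R,z_R$ (corresponding to $x_0,z_0$), a set $\cN_R$, and a solution of $\Delta f_R=n$ in $B_{8R}(x_R)$. They satisfy $\sfd(x_R,z_R)=o(R)$ and $\mm(\cN_R)\le C\delta_RR^n$. By Proposition \ref{prop:radial} i),
\begin{equation}\label{eq:shape}
v_R\coloneqq\min\{v,v_*(10R)\}=1+\min\{\sfd_{x_R},10R\}^{p'}+o(R^{p'})\qquad\text{on }M\setminus\cN_R.
\end{equation}
In particular, $v=v_R<v_*(10R)$ on $B_{9R}(x_R)\setminus\cN_R$. Estimate \eqref{eq:vol} follows from \eqref{eq:d2} at scale $R=1$, together with \eqref{eq:mono}.

\step{Step 2: matching the centers} We claim that, for $R<\bar R$,
\begin{equation}\label{eq:match}
D\coloneqq\sfd(z_R,z_{2R})\le C\ell_R.
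\end{equation}
By \eqref{eq:mono}, there is a point outside $\cN_R\cup\cN_{2R}$ at distance $o(R)$ from $x_R$. Evaluating \eqref{eq:shape} there, at both scales, gives $\sfd(x_R,x_{2R})=o(R)$. Hence $D=o(R)$.

Consider the annulus $B_{4R}(x_R)\setminus B_{2R}(x_R)$. By Proposition \ref{prop:hess} i) and iii), outside a subset of measure $C\delta_RR^n$ we have $\nabla w_R=\nabla w_{2R}$ and $|\nabla f_R|\ge R/2$. Both $|\nabla f_R|$ and $|\nabla f_{2R}|$ are at most $CR$ on the annulus. So, outside that subset, \eqref{eq:beta} gives
\[
|\nabla(f_R-f_{2R})|^2\le CR^{2-p'}\big(\beta(-\nabla w_R,\nabla f_R)+\beta(-\nabla w_{2R},\nabla f_{2R})\big).
\]
By Proposition \ref{prop:hess} ii), the integral of $|\nabla(f_R-f_{2R})|^2$ over the whole annulus is at most $C\delta_RR^{n+2}$. The function $f_R-f_{2R}$ is harmonic. Using the mean value inequality at points of $\partial B_{3R}(x_R)$, and then the maximum principle, we obtain
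\begin{equation}\label{eq:harm}
|\nabla(f_R-f_{2R})|\le CR\delta_R^{1/2}\le C\ell_R\qquad\text{in }B_{3R}(x_R).
\end{equation}

Suppose that $n\ge3$ and $D>0$. By \eqref{eq:harm} and the first part of \eqref{eq:d4}, there is $c\in(0,1/2)$ such that $|\nabla f_{2R}|\le D/4+C\ell_R$ in $B_{cD}(z_R)$. In this ball we have $\sfd_{z_{2R}}\ge D/2$. On the other hand, apply the second part of \eqref{eq:d4} to $f_{2R}$ on $B_{2D}(z_{2R})$. By doubling, the average of $|\nabla f_{2R}-\sfd_{z_{2R}}\nabla\sfd_{z_{2R}}|$ over $B_{cD}(z_R)$ is at most $C\ell_R$. Thus $D/4\le C\ell_R$.

Suppose that $n=2$. Toponogov's hinge theorem gives $|\sfd_{z_R}\nabla\sfd_{z_R}-\sfd_{z_{2R}}\nabla\sfd_{z_{2R}}|\ge D$ a.e. By \eqref{eq:d1} at both scales and \eqref{eq:harm}, the average of the left side over $B_R(z_R)$ is at most $C\ell_R$. This proves \eqref{eq:match}.

\step{Step 3: the estimate on a good set} Fix $z$ with $\sfd(z,z_1)\le K\delta^{1/n}$, and write $B_R=B_R(z)$. Constants and $o(1)$ terms may now depend on $K$. The numbers $\ell_R$ grow geometrically, so \eqref{eq:match} gives $\sfd(z,z_R)\le C\ell_R$ for every $R$. In particular, \eqref{eq:shape} holds with $z$ in place of $x_R$. Moreover, \eqref{eq:d3} applies at every scale with the same point $z$. By \eqref{eq:d3} and the Poincar\'e inequality, there are constants $A_R$ such that
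\begin{equation}\label{eq:scaleR}
\|\nabla(v_R-\sfd_z^{p'})\|_{L^p(B_R)}+R^{-1}\|v_R-\sfd_z^{p'}-A_R\|_{L^p(B_R)}\le C\delta_R^{1/n}R^{(n+p')/p}.
\end{equation}
On $B_R\setminus\cN_R$, which has measure at least $R^n/2$, we have $v_R=v_{2R}=v$. Hence $|A_R-A_{2R}|\le C\delta_R^{1/n}R^{p'}$. Summing, we see that \eqref{eq:scaleR} holds with $A\coloneqq A_1$ in place of $A_R$. By \eqref{eq:shape}, $A=1+o(1)$.

Define $\bar v\coloneqq A+\sfd_z^{p'}$ and $\bar U\coloneqq\bar v^{-(n-p)/p}$. Then $\bar U$ is a bubble with center $z$ and scale $A^{1/p'}=1+o(1)$. Let
\[
\mathcal A_1\coloneqq B_1,\qquad\mathcal A_R\coloneqq B_R\setminus B_{R/2}\ \ (R\ge2),\qquad\mathcal G\coloneqq\bigcup_R(\mathcal A_R\setminus\cN_R).
\]
On $\mathcal A_R\setminus\cN_R$ we have $v=v_R\simeq\bar v\simeq R^{p'}$, and therefore
\[
|\nabla(u-\bar U)|\le CR^{-np'/p}\big(|\nabla(v_R-\bar v)|+R^{-1}|v_R-\bar v|\big).
\]
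By \eqref{eq:scaleR} and $p<n$,
\begin{equation}\label{eq:good}
\int_{\mathcal G}|\nabla(u-\bar U)|^p\le C\sum_RR^{-\kappa}\delta_R^{p/n}=C\delta^{p/n}\sum_RR^{-\kappa(1-p/n)}\le C\delta^{p/n}.
\end{equation}

\step{Step 4: the complement} There are at most $C\log(1/\delta)$ scales. We have $|\nabla\bar U|^p\le CR^{-n-\kappa}$ on $\mathcal A_R$, and $\mm(B_r)\le Cr^n$ for $r\ge1$. Hence
\[
\int_{M\setminus\mathcal G}|\nabla\bar U|^p\le C\sum_RR^{-n-\kappa}\mm(\cN_R)+C\bar R^{-\kappa}\le C\delta\log(1/\delta)+C\delta^{p/n}\le C\delta^{p/n}.
\]
To estimate $\nabla u$, we split $M$ according to the values of $v$. Let
\[
L_1\coloneqq\{1/2\le v<v_*(1/2)\},\qquad L_R\coloneqq\{v_*(R/4)\le v<v_*(R/2)\}\quad(R\ge2).
\]
The complement of $\bigcup_RL_R$ is covered by Proposition \ref{prop:radial} ii). By \eqref{eq:shape}, each point of $L_R\setminus\cN_R$ lies in some $\mathcal A_{R'}$ with $R/4\le R'\le R$. So $L_R\setminus\mathcal G$ is covered by at most three sets $\cN_{R'}$ with $R'\le R$, and $\mm(L_R\setminus\mathcal G)\le C\delta_RR^n$. On $L_R$ we have $|\nabla u|^p\le CR^{-np'}|\nabla w_R|^p$. The last claim of Proposition \ref{prop:hess} i), rescaled, gives
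\[
\int_{L_R\setminus\mathcal G}|\nabla u|^p\le CR^{-np'}R^{p'}\big(\mm(L_R\setminus\mathcal G)+\delta_RR^n\big)\le C\delta.
\]
Summing over $R$, we get $\int_{M\setminus\mathcal G}|\nabla u|^p\le C\delta^{p/n}$. Together with \eqref{eq:good}, these estimates give $\|\nabla(u-\bar U)\|_p\le C\delta^{1/n}$.
\end{proof}

\subsection{Nonnegative sectional curvature}
We combine \eqref{eq:vol} with a volume gap. The argument for the gap follows \cite[Lemma 4.2]{ABFP} and the proof of \cite[Theorem 5.6]{NV3}.

\begin{proof}[Proof of Theorem \ref{thm:sect}]
Let $r(x)\coloneqq1+\sfd(x,\R^k\times\{y_0\})$. We claim that there is $\tau>0$ such that
\begin{equation}\label{eq:gap}
\mm(B_{r(x)}(x))^{1/n}\ge(1+\tau)\,r(x)\qquad\text{for all }x\in M.
\end{equation}
Suppose not. Then there are points $x_j\in\{0\}\times N$ with $\mm(B_{r_j}(x_j))/r_j^n\to1$, where $r_j=r(x_j)$. By \eqref{eq:mono}, $\mm(B_{sr_j}(x_j))/(sr_j)^n\to1$ for every $s>0$.

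If $r_j$ is bounded along a subsequence, then a limit point $x$ satisfies $\mm(B_s(x))=s^n$ for all $s$. This forces $\theta=1$, a contradiction.

If $r_j\to\infty$, then along a subsequence $(M,r_j^{-2}g)$ converges to an asymptotic cone $\R^k\times Y$, where $Y$ is the asymptotic cone of $N$. The points $x_j$ converge to a point $(0,y)$, with $y$ at distance one from the tip of $Y$. By volume convergence, the balls centered at $(0,y)$ have constant volume ratio. So $(0,y)$ is also a tip \cite{CC}, and $Y$ contains a line. But under ${\sf Sect}\ge0$, the asymptotic cone of $N$ contains a line only if $N$ does \cite[Theorem 4.6]{ABFP}. This proves \eqref{eq:gap}.

Let $z_1,\lambda$ be given by Theorem \ref{thm:precise}. By \eqref{eq:vol} and \eqref{eq:gap},
\[
\tau\,r(z_1)\le C\delta^{1/n}\max\{r(z_1),\lambda\}.
\]
For small $\delta$ this forces $r(z_1)\le K\lambda\delta^{1/n}$, with $K=C/\tau$. Hence $\lambda\ge K^{-1}\delta^{-1/n}$. Moreover, the second part of Theorem \ref{thm:precise} applies to the point $z\in\R^k\times\{y_0\}$ closest to $z_1$. The resulting bubble $U$ satisfies $|a|\lambda^{n/p^*}\le C\|U\|_{p^*}\le C\|u\|_{p^*}$, by \eqref{eq:mono} and \eqref{eq:sob}. This gives the bound on $\sup|U|=|a|$.
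\end{proof}

\subsection{Optimality of the exponent}
\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Let $\alpha=\theta^{1/(n-1)}<1$. Choose a smooth concave function $h$ with $h(t)=t$ near $0$ and $h(t)=\alpha(t+1)$ for large $t$. The metric $g=\d t^2+h(t)^2g_{\mathbb S^{n-1}}$ has ${\sf Sect}\ge0$ and ${\sf AVR}=\theta$. For small $\eps>0$, consider
\[
u_\eps\coloneqq U(r),\qquad r\coloneqq\eps(t+1),
\]
with $U$ as in Section \ref{sec:radial}. We work with the metric $\eps^2g$, which changes neither $\delta(u_\eps)$ nor ${\rm dist}(u_\eps)$. In this metric, the distance from the pole is $s\coloneqq r-\eps$, and the warping function is at most $s$. In this proof, constants may depend on $h$.

Outside the set $\{r\le C\eps\}$, which has measure $O(\eps^n)$, the function $r$ pushes $\mm$ forward to $\mm_0$. Hence $\int u_\eps^{p^*}$ and $\int|\nabla u_\eps|^p$ differ from their model values by $O(\eps^n)$. Therefore
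\[
\delta(u_\eps)\le C\eps^n.
\]
It suffices to show that ${\rm dist}(u_\eps)\ge c\eps$ for small $\eps$. Positivity of $\delta(u_\eps)$ then follows from Theorem \ref{thm:main}.

Suppose instead that, along a sequence $\eps\to0$, there are bubbles $\bar U$ with centers $z$ such that $\|\nabla(u_\eps-\bar U)\|_p=o(\eps)$. By \eqref{eq:sob}, also $\|u_\eps-\bar U\|_{p^*}=o(\eps)$. By Chebyshev's inequality, we can choose points $x_1\in\{1<r<2\}$ and $x_2\in\{9<r<10\}$, outside the cut locus of $z$ and different from $z$, at which
\[
|u_\eps-\bar U|+|\nabla(u_\eps-\bar U)|=o(\eps).
\]
We can also require that the angular coordinate of $x_2$ is within distance $1$ of that of $z$. If $z$ is the pole, no such condition is needed.

In particular, $\bar U>0$. Write $\bar v=\bar U^{-p/(n-p)}=A+B\sfd_z^{p'}$ and $v=1+r^{p'}$. Then
\[
(|\nabla\bar v|/p')^p=B^{p-1}(\bar v-A),\qquad(|\nabla v|/p')^p=v-1.
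\]
At $x_1$ and $x_2$ we have $\bar v=v+o(\eps)$ and $|\nabla\bar v|=|\nabla v|+o(\eps)$. Since $v(x_2)-v(x_1)\ge1$, comparing the two affine relations gives $B=1+o(\eps)$ and $A=1+o(\eps)$. Consequently,
\[
\sfd_z(x_i)=r(x_i)+o(\eps),\qquad i=1,2.
\]
For $i=1$ this yields $s(z)\le s(x_1)+\sfd_z(x_1)\le5<s(x_2)$. Join $z$ to $x_2$ by moving first along the sphere $\{s=s(z)\}$ and then radially. This path shows that
\[
\sfd_z(x_2)\le s(z)+\big(s(x_2)-s(z)\big)=r(x_2)-\eps,
\]
which contradicts the case $i=2$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ABFP} G. Antonelli, E. Bru\`e, M. Fogagnolo, M. Pozzetta, \emph{On the existence of isoperimetric regions in manifolds with nonnegative Ricci curvature and Euclidean volume growth}, Calc. Var. Partial Differential Equations 61 (2022).
\bibitem{Aub} T. Aubin, \emph{Probl\`emes isop\'erim\'etriques et espaces de Sobolev}, J. Differential Geom. 11 (1976).
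\bibitem{BK} Z. M. Balogh, A. Krist\'aly, \emph{Sharp isoperimetric and Sobolev inequalities in spaces with nonnegative Ricci curvature}, Math. Ann. 385 (2023).
\bibitem{BE} G. Bianchi, H. Egnell, \emph{A note on the Sobolev inequality}, J. Funct. Anal. 100 (1991).
\bibitem{Bre} S. Brendle, \emph{Sobolev inequalities in manifolds with nonnegative curvature}, Comm. Pure Appl. Math. 76 (2023).
\bibitem{BZ} Yu. D. Burago, V. A. Zalgaller, \emph{Geometric Inequalities}, Springer, 1988.
\bibitem{Bus} P. Buser, \emph{A note on the isoperimetric constant}, Ann. Sci. \'Ecole Norm. Sup. 15 (1982).
\bibitem{CMM} F. Cavalletti, F. Maggi, A. Mondino, \emph{Quantitative isoperimetry \`a la Levy--Gromov}, Comm. Pure Appl. Math. 72 (2019).
\bibitem{CMS} F. Cavalletti, A. Mondino, D. Semola, \emph{Quantitative Obata's theorem}, Anal. PDE 16 (2023).
\bibitem{CC} J. Cheeger, T. H. Colding, \emph{Lower bounds on Ricci curvature and the almost rigidity of warped products}, Ann. of Math. 144 (1996).
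\bibitem{CY} S. Y. Cheng, S. T. Yau, \emph{Differential equations on Riemannian manifolds and their geometric applications}, Comm. Pure Appl. Math. 28 (1975).
\bibitem{CEMS} D. Cordero-Erausquin, R. J. McCann, M. Schmuckenschl\"ager, \emph{A Riemannian interpolation inequality \`a la Borell, Brascamp and Lieb}, Invent. Math. 146 (2001).
\bibitem{CNV} D. Cordero-Erausquin, B. Nazaret, C. Villani, \emph{A mass-transportation approach to sharp Sobolev and Gagliardo--Nirenberg inequalities}, Adv. Math. 182 (2004).
\bibitem{DE} L. Diening, F. Ettwein, \emph{Fractional estimates for non-differentiable elliptic systems with general growth}, Forum Math. 20 (2008).
\bibitem{FV} M. Fathi, I. Y. Violo, \emph{Quantitative stability in distribution for the Sobolev inequality under curvature dimension condition}, arXiv:2607.05304.
\bibitem{FMP} A. Figalli, F. Maggi, A. Pratelli, \emph{A mass transportation approach to quantitative isoperimetric inequalities}, Invent. Math. 182 (2010).
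\bibitem{FZ} A. Figalli, Y. R.-Y. Zhang, \emph{Sharp gradient stability for the Sobolev inequality}, Duke Math. J. 171 (2022).
\bibitem{HK} P. Haj\l asz, P. Koskela, \emph{Sobolev met Poincar\'e}, Mem. Amer. Math. Soc. 145 (2000).
\bibitem{Kri} A. Krist\'aly, \emph{Sharp Sobolev inequalities on noncompact Riemannian manifolds with ${\sf Ric}\ge0$ via Optimal Transport theory}, arXiv:2307.03527.
\bibitem{LS} P. Li, R. Schoen, \emph{$L^p$ and mean value properties of subharmonic functions on Riemannian manifolds}, Acta Math. 153 (1984).
\bibitem{McC} R. J. McCann, \emph{Polar factorization of maps on Riemannian manifolds}, Geom. Funct. Anal. 11 (2001).
\bibitem{NV1} F. Nobili, I. Y. Violo, \emph{Stability of Sobolev inequalities on Riemannian manifolds with Ricci curvature lower bounds}, Adv. Math. 440 (2024).
\bibitem{NV2} F. Nobili, I. Y. Violo, \emph{Fine P\'olya--Szeg\H{o} rearrangement inequalities in metric spaces and applications}, preprint (2024).
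\bibitem{NV3} F. Nobili, I. Y. Violo, \emph{Generalized existence of extremizers for the sharp $p$-Sobolev inequality on Riemannian manifolds with nonnegative curvature}, arXiv:2506.20592.
\bibitem{Oss} R. Osserman, \emph{Bonnesen-style isoperimetric inequalities}, Amer. Math. Monthly 86 (1979).
\bibitem{SST} K. Shiohama, T. Shioya, M. Tanaka, \emph{The Geometry of Total Curvature on Complete Open Surfaces}, Cambridge University Press, 2003.
\bibitem{Tal76} G. Talenti, \emph{Best constant in Sobolev inequality}, Ann. Mat. Pura Appl. 110 (1976).
\bibitem{Tal79} G. Talenti, \emph{Nonlinear elliptic equations, rearrangements of functions and Orlicz spaces}, Ann. Mat. Pura Appl. 120 (1979).
\bibitem{Wei} H. F. Weinberger, \emph{Remark on the preceding paper of Serrin}, Arch. Rational Mech. Anal. 43 (1971).
\end{thebibliography}
\end{document}
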